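# Weak $L^6$ estimates on convex curves and the sharp short-time Strichartz estimate on the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deng, Fan, Guo, Guo and Luo proved a lossless weak $L^6$ estimate for the Schrödinger equation on the circle. We prove a stronger level-set estimate, valid on every time interval and for every uniformly convex dispersion relation. It shows that the sharp $L^6$ constant for $N$ frequencies and time $T\ge N^{-2}$ is comparable to $(1+T\log N)^{1/6}$. In particular there is no loss up to time $1/\log N$, which those authors left open. It also gives the weak $L^6$ estimate, with an absolute constant, for every finite planar set in convex position. The same method treats caps of arbitrary sizes along any strictly convex curve.

## 1. Introduction

Write $e(s)=e^{2\pi is}$ and $\mathbb T=\mathbb R/\mathbb Z$. Constants $C$, and those implied by $\lesssim$, are absolute unless a subscript says otherwise.

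### Previous results

Let $S\subset\mathbb Z$ have $N\ge2$ elements, and let $u=\sum_{n\in S}a_ne(nx+n^2t)$. Deng, Fan, Guo, Guo and Luo [DFGGL] proved by a 3-adic argument that
$$\|u\|_{L^{6,\infty}(\mathbb T^2)}\lesssim\|a\|_2. \tag{1}$$
This implies $\|u\|_{L^6(\mathbb T^2)}\lesssim(\log N)^{1/6}\|a\|_2$, which was found independently by Li and Yung [LY] and is sharp by Bourgain [B]. To my knowledge, the best results beyond (1) are the following.

* **Short times.** For frequencies in $[-N,N]$, Skouloudis and Yu [SY] proved a lossless $L^6$ estimate on $\mathbb T\times[0,(\log N)^{-C}]$ for some constant $C$. The estimate on $[0,1/\log N]$ is the analogue of a theorem of Herr and Kwak [HK] on $\mathbb T^2$. It is left open in [DFGGL].
* **Other curves.** The logarithmic bound holds for rational points on the circle [LY]. Xie and Zhang [XZ] extended (1) to lattice circles and to integer points on certain 3-adic graphs. For $N$ points on a general strictly convex curve, Cushman, Demeter and Wu [CDW1] bounded the threefold additive energy by $C_\varepsilon N^{3+\varepsilon}$.
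* **Caps.** Du [D] proved (4) below for the standard $\delta\times\delta^2$ caps of the real parabola, and deduced lossless decoupling for $p<6$. For arbitrary partitions of the parabola, $L^6$ decoupling is known with an $N^\varepsilon$ loss [CDW2].

### New results

For measurable $E\subset\mathbb R^2$, put
$$\mu_T(E)=\limsup_{R\to\infty}\frac1{2R}\,\big|E\cap([-R,R]\times[0,T])\big|.$$
If $E$ is 1-periodic in $x$, this is its measure in $\mathbb T\times[0,T]$.

**Theorem 1.** *Let $S\subset\mathbb R$ be finite and 1-separated. Suppose that $\phi(\xi)-\xi^2/2$ is convex on an open interval containing $S$, and let*
$$u(x,t)=\sum_{\xi\in S}a_\xi\, e(\xi x+\phi(\xi)t).$$
*There is a measurable $c:(0,\infty)\to[0,\infty)$, depending only on $u$, such that for all $\lambda,T>0$,*
$$\lambda^6\mu_T(|u|>\lambda)\le CT\|a\|_2^6+c(\lambda),\qquad \int_0^\infty c(\lambda)\frac{d\lambda}{\lambda}\le C\|a\|_2^6. \tag{2}$$

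Taking $\phi(\xi)=\xi^2$ and $T=1$, and averaging (2) over heights in $[\lambda/2,\lambda]$, recovers (1). The gain is that each dyadic height costs only $T$, apart from an error whose total over all heights is bounded.

**Corollary 2.** *If moreover $S\subset\mathbb Z$ and $\#S=N\ge2$, then for every $T>0$,*
$$\|u\|_{L^6(\mathbb T\times[0,T])}\lesssim(1+T\log N)^{1/6}\|a\|_2. \tag{3}$$
*For $\phi(\xi)=\xi^2$ and $S=\{1,\dots,N\}$, this is sharp for all $T\ge N^{-2}$. In particular,*
$$\|e^{it\Delta}P_{\le N}f\|_{L^6(\mathbb T\times[0,1/\log N])}\lesssim\|f\|_{L^2(\mathbb T)},$$
*and the time scale $1/\log N$ is optimal.*

A finite planar set is *in convex position* if each of its points is a vertex of its convex hull. Let $\bar d$ and $\mathcal M$ denote upper density and mean value over the squares $[-R,R]^2$ as $R\to\infty$. In the periodic case they are the measure and the integral on the torus.

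**Corollary 3.** *Let $P\subset\mathbb R^2$ be a set of $N\ge2$ points in convex position, and let $F(z)=\sum_{\zeta\in P}a_\zeta e(\zeta\cdot z)$. Then*
$$\sup_{\lambda>0}\lambda^6\,\bar d(|F|>\lambda)\lesssim\|a\|_2^6 .$$
*Hence $\mathcal M|F|^p\lesssim_p\|a\|_2^p$ for $2\le p<6$, and $\mathcal M|F|^6\lesssim\|a\|_2^6\log N$. In particular,*
$$\#\{(\zeta_1,\dots,\zeta_6)\in P^6:\ \zeta_1+\zeta_2+\zeta_3=\zeta_4+\zeta_5+\zeta_6\}\lesssim N^3\log N .$$

This replaces the $N^\varepsilon$ of [CDW1] by $\log N$, which is optimal by the integer parabola. No arithmetic, smoothness or quantitative curvature hypothesis is needed. For example, the corollary applies to eigenfunctions on every flat two-dimensional torus.

**Theorem 4.** *Let $\phi$ be strictly convex on an open interval, and let $\theta_1,\dots,\theta_N$ be disjoint compact subintervals. Let $K_j$ be the convex hull of the graph of $\phi$ over $\theta_j$. If $f_j\in L^2(\mathbb R^2)$ has Fourier support in $K_j$, then*
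$$\sup_{\lambda>0}\lambda^6\,\Big|\Big\{\Big|\sum_jf_j\Big|>\lambda\Big\}\Big|\lesssim\Big(\sum_j\|f_j\|_\infty^2\Big)^2\sum_j\|f_j\|_2^2. \tag{4}$$
*If each $\widehat{f_j}$ is supported in a parallelogram whose concentric double lies in $K_j$, then also*
$$\Big\|\sum_jf_j\Big\|_p\lesssim_p\Big(\sum_j\|f_j\|_p^2\Big)^{1/2},\qquad 2\le p<6. \tag{5}$$

This contains Du's weak estimate. Indeed, for $M\ge1$, the cap $\{|\xi-\xi_0|\le M\delta,\ |\omega-\xi^2|\le M\delta^2\}$ lies in the hull of the graph of $\xi^2-M\delta^2$ over $[\xi_0-2M\delta,\xi_0+2M\delta]$. For $\delta$-separated centres, these intervals split into $O(M)$ families of disjoint intervals.

### Method

We stop when a square function doubles, bound the stopping set by a variance, and apply a local bilinear estimate there. This outline comes from the high–low method of Guth, Maldague and Wang [GMW], as sharpened in [DFGGL, LY, D]. The reduction to a bilinear estimate is a variant of the Bourgain–Guth argument [BG].

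The new point is that no pruning of wave packets is needed. For each height $\lambda$ we use a single partition into $O(\lambda^2)$ blocks, chosen by $\ell^2$ mass rather than by length, in the diameter-free spirit of [CDW1]. On a stopping disc, the short blocks are negligible and the long blocks are almost orthogonal. Since the function is never modified, the variance can be estimated directly on any time interval.

## 2. Blocks

Sections 2 and 3 treat both theorems at once. Let $\phi$ be strictly convex, with right derivative $v$. Let $\theta_1<\dots<\theta_N$ be disjoint compact intervals, possibly points, and let $K_j$ be as in Theorem 4. Let $f_j$ be a nonzero bounded function whose spectrum (Fourier support) lies in $K_j$, and put $b_j=\|f_j\|_\infty^2$. In Theorem 1 we have $\theta_j=\{\xi_j\}$ and $f_j=a_je(\xi_jx+\phi(\xi_j)t)$.

A *block* is a nonempty set $I$ of consecutive indices. Let $\theta_I$ be the smallest interval containing $\theta_j$ for all $j\in I$, and put
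$$F_I=\sum_{j\in I}f_j,\qquad A_I=\sum_{j\in I}b_j,\qquad V_I=[v(\min\theta_I),\,v(\max\theta_I)].$$
Disjoint blocks have disjoint intervals $V_I$, arranged in the same order. Every chord of the graph over $\theta_I$ has slope in $V_I$. Taking convex combinations of chords gives the following fact.

**(★)** If $j<l$ lie in $I$, every vector in $K_l-K_j$ has positive first coordinate and slope in $V_I$.

A *$\kappa$-partition* of a block $J$ is a partition into at most $2A_J/\kappa+1$ blocks $I$, each of which is a singleton or has $A_I\le\kappa$. To construct one, repeatedly remove the longest initial block of mass at most $\kappa$, or the first index if its mass exceeds $\kappa$. Any two consecutive blocks then have total mass greater than $\kappa$, which gives the count.

Call an ordered pair of disjoint blocks $(J_1,J_2)$ *separated* if $\operatorname{dist}(V_{J_1},V_{J_2})\ge|V_{J_1}|$. Put
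$$U_\lambda(J_1,J_2)=\{\min(|F_{J_1}|,|F_{J_2}|)>\lambda\}.$$
Fix $L=400$, so that $6^6L^{-2}\le1/2$.

**Lemma 5.** *Let $\mathcal P$ be an $(A_J/L)$-partition of $J$. Then*
$$\{|F_J|>\lambda\}\subset\bigcup_{I\in\mathcal P}\{|F_I|>\lambda/6\}\ \cup\bigcup_{\substack{I,I'\in\mathcal P\\ (I,I')\text{ separated}}}U_{\lambda/(6L)}(I,I').$$

*Proof.* Suppose that at some point $|F_J|>\lambda$, while $|F_I|\le\lambda/6$ for all $I\in\mathcal P$. Since $\#\mathcal P\le3L$, at least four blocks have $|F_I|>\lambda/(6L)$. Otherwise $|F_J|\le3\lambda/6+3L\cdot\lambda/(6L)=\lambda$.

Among four such blocks, let $I$ have the shortest $V_I$. Some block $I'$ of the four is not adjacent to $I$ in their order, so a third one, $I''$, lies between them. Then $\operatorname{dist}(V_I,V_{I'})\ge|V_{I''}|\ge|V_I|$. ∎

## 3. A covering lemma

Fix a separated pair $(J_1,J_2)$ with $A_{J_1}+A_{J_2}=1$. Let $\Delta=\operatorname{dist}(V_{J_1},V_{J_2})>0$, and let $v_0$ be the endpoint of $V_{J_1}$ nearest to $V_{J_2}$. Throughout this section we use the coordinates
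$$y=x+v_0t,\qquad \tau=\pm\Delta t, \tag{6}$$
with the plus sign exactly when $J_2$ is to the right of $J_1$. Discs, distances and spectra all refer to these coordinates.

A frequency slope $s$ becomes $\pm(s-v_0)/\Delta$. Let $\gamma_i$ be the transformed arc over $\theta_{J_i}$. Its chords lie in the double cone $\Gamma_i$, where $\Gamma_1$ consists of the lines through $0$ with slope in $[-1,0]$, and $\Gamma_2$ of those with slope in $[1,\infty]$.

For a block $I\subset J_i$, project the hull of its arc onto the $i$-th coordinate axis, and let $\ell(I)$ be the length of the projection. The $i$-th coordinate is strictly monotone on $\gamma_i$, and we have the following facts.

* **(G1)** The hull has diameter at most $\sqrt2\,\ell(I)$. Disjoint blocks in $J_i$ have disjoint projections, arranged in order.
* **(G2)** $K_l-K_j\subset\Gamma_i$ for distinct $j,l\in J_i$, by (★).
* **(G3)** A vector within distance $\rho$ of both $\Gamma_1$ and $\Gamma_2$ has length at most $3\rho$, since it makes an angle of at least $\pi/8$ with one of the cones.

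**Lemma 6.** *There is an absolute $C_0\ge2$ with the following property. Partition $J_1$ and $J_2$ into at most $n$ blocks $I$ in total, and let $g=\sum_I|F_I|^2$. Let $B$ be a disc such that $g$ has average at most $2$ on each concentric dilate $\rho B$, $\rho\ge1$. Then*
$$|B\cap U_{C_0\sqrt n}(J_1,J_2)|\lesssim n^{-2}|B|.$$

*Proof.* Translations and isotropic dilations preserve (G1)–(G3) and the numbers $b_j$, so we may take $B$ to be the unit disc. Fix a Schwartz function $\psi$ with $|\psi|\ge1$ on $B$ and with spectrum in the unit disc. Each $\psi f_j$ is Schwartz. Summing over dyadic annuli gives
$$\sum_I\|\psi F_I\|_2^2=\int|\psi|^2g\lesssim1. \tag{7}$$

Call $I$ *short* if $\ell(I)\le1$, and *long* otherwise. If $I$ is short, the spectrum of $\psi F_I$ lies in a disc of radius 3, so $\|\psi F_I\|_\infty\lesssim\|\psi F_I\|_2$. By Cauchy–Schwarz and (7),
$$\sum_{I\text{ short}}\|\psi F_I\|_\infty\lesssim\sqrt n .$$
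Let $G_i=\sum\psi F_I$, summed over the long blocks in $J_i$. If $C_0$ is large enough, then $|G_1|,|G_2|>\sqrt n$ on $B\cap U_{C_0\sqrt n}(J_1,J_2)$. By Chebyshev's inequality it suffices to prove
$$\|G_1G_2\|_2\lesssim1. \tag{8}$$

The 1-neighbourhoods of disjoint intervals of length greater than 1 have bounded overlap. Hence (G1), Plancherel and (7) give $\|G_i\|_2\lesssim1$.

Call an index $j$ *wide* if $\ell(\{j\})>1$. Every wide index belongs to a long block. Write $G_i=H_i+W_i$, where $W_i=\sum\psi f_j$ is summed over the wide $j\in J_i$. The same bounded overlap gives $\|W_i\|_2^2\lesssim A_{J_i}\le1$. Therefore $\|H_i\|_2\lesssim1$.

The spectrum $\Sigma_i$ of $H_i$ lies within distance 3 of $\gamma_i$. For any $\zeta$, the difference of two points of $\Sigma_1\cap(\zeta-\Sigma_2)$ is within distance 6 of both cones. By (G3), this intersection has diameter at most 18. Cauchy–Schwarz gives
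$$|\widehat{H_1}*\widehat{H_2}(\zeta)|^2\lesssim\big(|\widehat{H_1}|^2*|\widehat{H_2}|^2\big)(\zeta),$$
and hence $\|H_1H_2\|_2\lesssim1$. In the setting of Theorem 1 there are no wide indices, so this already proves (8).

In general, list the wide indices of $J_i$ in order and write $|W_i|^2=D_i+O_i$. Here $D_i$ collects the terms $|\psi|^2f_j\overline{f_l}$ with $j$ and $l$ at most 30 places apart in the list. Then $|D_i|\le61|\psi|^2$. By (G1) and (G2), the spectrum of $O_i$ lies within distance 2 of $\Gamma_i$ and at distance at least 28 from the origin. The spectrum of $|H_i|^2$ lies within distance 6 of $\Gamma_i$. Thus (G3) gives
$$\int O_1O_2=\int O_1|H_2|^2=\int O_2|H_1|^2=0.$$
It follows that $\int|W_1H_2|^2=\int D_1|H_2|^2\lesssim1$, and likewise $\int|H_1W_2|^2\lesssim1$. Finally,
$$\int|W_1W_2|^2=\int\big(D_1|W_2|^2+D_2|W_1|^2-D_1D_2\big)\lesssim1.$$
This proves (8). ∎

Put $\lambda_0=2C_0$.

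**Lemma 7.** *Let $\lambda\ge\lambda_0$ and $\kappa=\lambda_0^2/\lambda^2$. Take $\kappa$-partitions of $J_1$ and $J_2$, and let $g=\sum_I|F_I|^2$ over their blocks. Suppose that $g$ has average less than 2 on every disc of radius at least $r_0$. Then every measurable $U\subset U_\lambda(J_1,J_2)$ satisfies*
$$|U|\lesssim\lambda^{-4}\int_{U^*}(g-1)_+^2, \tag{9}$$
*where $U^*$ is the $r_0$-neighbourhood of $U$.*

*Proof.* There are at most $2/\kappa+2\le n:=4/\kappa$ blocks, and $\lambda=C_0\sqrt n$. For $z\in U$, Cauchy–Schwarz gives $g(z)>\lambda^2/n\ge4$.

By continuity, there is a largest disc $B_z$ centred at $z$ on which $g$ has average exactly 2. Its radius is less than $r_0$, and all larger concentric discs have average less than 2. By Jensen's inequality,
$$|B_z|\le\int_{B_z}(g-1)_+^2.$$
The Vitali covering lemma gives a countable disjoint subfamily $\{B_m\}$ with $U\subset\bigcup_m5B_m$. Lemma 6 applies to each $5B_m$. Hence $|U|\lesssim n^{-2}\sum_m|B_m|$, and (9) follows. ∎

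The change of variables (6) multiplies both sides of (9) by the same Jacobian. So (9) also holds for the measure $dx\,dt$.

## 4. Proof of Theorem 1

Discard zero coefficients, and write $S=\{\xi_1<\dots<\xi_N\}$ and $b_j=|a_j|^2$. The hypothesis on $\phi$ gives
$$v(\xi')-v(\xi)\ge\xi'-\xi\qquad(\xi<\xi'). \tag{10}$$
We use the Montgomery–Vaughan mean value inequality [MV]: if the real numbers $\omega_m$ are $\gamma$-separated and $X$ is an interval, then
$$\int_X\Big|\sum_m d_me(\omega_ms)\Big|^2ds\le(|X|+\gamma^{-1})\sum_m|d_m|^2. \tag{11}$$
The set function $\mu_T$ is monotone, finitely subadditive, and at most $T$. Write $\|c\|_*=\int_0^\infty c(\lambda)\,d\lambda/\lambda$. This quantity is invariant under dilations of $\lambda$.

**Proposition 8.** *Let $(J_1,J_2)$ be separated, and put $A=A_{J_1}+A_{J_2}$. There is a function $c_{J_1,J_2}\ge0$ with $\|c_{J_1,J_2}\|_*\lesssim A^3$ such that, for all $\lambda,T>0$,*
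$$\lambda^6\mu_T(U_\lambda(J_1,J_2))\le CTA^3+c_{J_1,J_2}(\lambda).$$

*Proof.* By homogeneity take $A=1$, and write $U_\lambda=U_\lambda(J_1,J_2)$. All indices below lie in $J_1\cup J_2$. If $\lambda<\lambda_0$, the bound $\mu_T\le T$ suffices, so assume $\lambda\ge\lambda_0$. By (10),
$$\Delta\ge1,\qquad \#J_1\le|V_{J_1}|+1\le2\Delta.$$

**Case 1: $T<1/\Delta$.** The terms of $F_{J_1}F_{J_2}$ with $x$-frequency $k$ have $t$-frequencies $\phi(\xi_j)+\phi(k-\xi_j)$, where $j\in J_1$ and $k-\xi_j\in\theta_{J_2}$. Between two such values of $\xi_j$, the function $\phi(\xi)+\phi(k-\xi)$ has derivative $v(\xi)-v(k-\xi)$ almost everywhere. This derivative has constant sign and absolute value at least $\Delta$. So these $t$-frequencies are $\Delta$-separated.

Orthogonality in $x$, (11) and Chebyshev's inequality give
$$\lambda^4\mu_T(U_\lambda)\le T+\Delta^{-1}\le2\Delta^{-1}.$$
Also $|F_{J_1}|^2\le\#J_1\le2\Delta$, so $U_\lambda$ is empty if $\lambda^2>2\Delta$. Therefore
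$$\lambda^6\mu_T(U_\lambda)\le c_1(\lambda):=2\lambda^2\Delta^{-1}\mathbf 1_{\{\lambda^2\le2\Delta\}},\qquad\|c_1\|_*=2.$$

**Case 2: $T\ge1/\Delta$.** Take $\kappa$ and $g$ as in Lemma 7. Apply (11) in the variable $y$ to each $F_I$, with $\tau$ fixed. The average of $g$ on any disc of radius $r\ge1$ is then at most
$$\frac{2r(2r+1)}{\pi r^2}\le\frac6\pi<2.$$
So Lemma 7 applies with $r_0=1$ to $U=U_\lambda\cap([-R,R]\times[0,T])$. Since $1/\Delta\le\min(T,1)$, formula (6) shows that $U^*$ lies in
$$\{|x|\le R+1+|v_0|,\ -T\le t\le2T\}.$$
Letting $R\to\infty$, we get
$$\lambda^6\mu_T(U_\lambda)\lesssim\lambda^2\lim_{R\to\infty}\frac1{2R}\int_{-R}^R\int_{-T}^{2T}(g-1)^2\,dt\,dx. \tag{12}$$

Write $j\sim l$ if $j$ and $l$ lie in the same block of the partition. Then
$$g-1=\sum_{k\ne0}e(kx)\sum_{\substack{j\sim l\\ \xi_l-\xi_j=k}}a_l\overline{a_j}\;e\big((\phi(\xi_j+k)-\phi(\xi_j))t\big).$$
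By (10), the function $\phi(\xi+k)-\phi(\xi)$ is monotone, with derivative of absolute value at least $|k|$. So for fixed $k$ the $t$-frequencies are $|k|$-separated. By (11), the limit in (12) is at most
$$2\sum_{j<l,\ j\sim l}\Big(3T+\frac1{\xi_l-\xi_j}\Big)b_jb_l .$$

Only blocks that are not singletons contribute, and these have mass at most $\kappa$. Hence $\sum_{j<l,\,j\sim l}b_jb_l\le\kappa$. Moreover, each contributing pair satisfies
$$m_{jl}:=\sum_{j\le i\le l}b_i\le\kappa.$$
Since $\kappa=\lambda_0^2/\lambda^2$, we obtain
$$\lambda^6\mu_T(U_\lambda)\lesssim T+c_2(\lambda),\qquad c_2(\lambda):=\lambda^2\sum_{j<l}\frac{b_jb_l}{\xi_l-\xi_j}\mathbf 1_{\{\lambda^2m_{jl}\le\lambda_0^2\}}.$$

It remains to bound $\|c_2\|_*$. Integrating in $\lambda$ and applying the arithmetic–geometric mean inequality gives
$$\|c_2\|_*=\frac{\lambda_0^2}2\sum_{j<l}b_l\cdot\frac{b_j}{m_{jl}}\cdot\frac1{\xi_l-\xi_j}
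\le\frac{\lambda_0^2}4\sum_{j<l}\Big(\frac{b_j^2b_l}{m_{jl}^2}+\frac{b_l}{(\xi_l-\xi_j)^2}\Big).$$
For fixed $j$, the numbers $m_{jl}$ increase from $b_j$ in steps $b_l$. Therefore
$$\sum_{l>j}\frac{b_l}{m_{jl}^2}\le\int_{b_j}^\infty\frac{ds}{s^2}=\frac1{b_j}.$$
For fixed $l$, separation gives $\sum_{j<l}(\xi_l-\xi_j)^{-2}\le\pi^2/6$. Thus $\|c_2\|_*\lesssim\sum_jb_j=1$.

Neither $c_1$ nor $c_2$ depends on $T$. Take $c_{J_1,J_2}=c_1+Cc_2$. ∎

*Proof of Theorem 1.* We show by induction on $\#J$ that, for a large absolute constant $M$, each block $J$ has a function $c_J\ge0$ such that for all $\lambda,T>0$,
$$\lambda^6\mu_T(|F_J|>\lambda)\le MTA_J^3+c_J(\lambda),\qquad\|c_J\|_*\le MA_J^3. \tag{13}$$
If $J$ is a singleton, then $|F_J|^2=A_J$. The left side is at most $TA_J^3$, and we take $c_J=0$.

Otherwise let $\mathcal P$ be an $(A_J/L)$-partition of $J$, and let $\mathcal P'$ be the set of its blocks that are not singletons. These are proper sub-blocks of $J$, and
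$$6^6\sum_{I\in\mathcal P'}A_I^3\le6^6L^{-2}A_J^3\le\tfrac12A_J^3.$$
Define
$$c_J(\lambda)=6^6\sum_{I\in\mathcal P'}c_I(\lambda/6)+(6L)^6\sum_{\substack{I,I'\in\mathcal P\\(I,I')\text{ separated}}}c_{I,I'}\big(\lambda/(6L)\big).$$
Apply Lemma 5. Use the induction hypothesis on $\mathcal P'$, the bound $TA_I^3$ on singletons, and Proposition 8 on the at most $(3L)^2$ separated pairs. This gives both inequalities in (13) with $M/2+C'$ in place of $M$, where $C'\ge1$ is absolute and independent of $M$. Taking $M=2C'$ closes the induction. ∎

## 5. Proofs of the corollaries

Normalize $\|a\|_2=1$, so that the sums are bounded by $\sqrt N$.

*Proof of Corollary 2.* By Theorem 1,
$$\int_0^T\!\!\int_{\mathbb T}|u|^6\le T+6\int_1^{\sqrt N}\big(CT+c(\lambda)\big)\frac{d\lambda}\lambda\lesssim1+T\log N.$$

For sharpness, take $\phi(\xi)=\xi^2$ and $a_n=N^{-1/2}$ for $1\le n\le N$. Then $|u|\ge\sqrt N/2$ for $0\le x\le1/(20N)$ and $0\le t\le1/(20N^2)$. So the integral is $\gtrsim1$ when $T\ge N^{-2}$.

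Next, $Q(t)=\int_{\mathbb T}|u|^6dx$ is an even trigonometric polynomial with nonnegative coefficients. Its constant term is $q_0=\|u\|_{L^6(\mathbb T^2)}^6$, and $q_0\gtrsim\log N$ by [B, p. 118]. The function $(1-|t|/T)_+$ has nonnegative Fourier transform, so
$$\int_0^TQ\,dt\ge\frac12\int_{\mathbb R}(1-|t|/T)_+\,Q(t)\,dt\ge\frac{Tq_0}2\gtrsim T\log N.\qquad∎$$

*Proof of Corollary 3.* Choose a continuous $\Phi$ with $\mathbf 1_{(\lambda,\infty)}\le\Phi\le\mathbf 1_{(\lambda/2,\infty)}$. By the Weierstrass theorem, $\Phi(|F|)$ is a uniform limit of polynomials in $|F|^2$. Hence its averages over rectangles converge to $\mathcal M\Phi(|F|)$ as both side lengths tend to infinity. For the same reason, this mean is unchanged by invertible linear changes of variable.

Choose axes in which the points of $P$ have distinct first coordinates. Then $P$ splits into a lower chain with strictly increasing successive slopes and an upper chain with strictly decreasing successive slopes. By a union bound and a reflection, it suffices to treat a lower chain $(\xi_j,\omega_j)$.

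Dilate the first coordinate so that the $\xi_j$ are 1-separated. Then dilate the second until the successive slopes of the points $(\xi_j,\omega_j-\xi_j^2/2)$ increase. Piecewise linear interpolation of these points gives a function $\phi$ with $\phi(\xi_j)=\omega_j$ and $\phi-\xi^2/2$ convex on $\mathbb R$.

These changes of variable turn $F$ into a sum $u$ as in Theorem 1. Since $c$ does not depend on $T$,
$$\bar d(|F|>\lambda)\le\mathcal M\Phi(|F|)=\mathcal M\Phi(|u|)\le\limsup_{T\to\infty}T^{-1}\mu_T(|u|>\lambda/2)\lesssim\lambda^{-6}.$$
The moment bounds follow from
$$\mathcal M|F|^p\le1+p\int_1^{\sqrt N}\lambda^{p-1}\,\bar d(|F|>\lambda)\,d\lambda,$$
which holds by the layer-cake formula and the reverse Fatou lemma. The number of additive sextuples equals $\mathcal M|F|^6$ when all coefficients are 1. ∎

## 6. Proof of Theorem 4

For a block $I$, put
$$E_I=\sum_{j\in I}\|f_j\|_2^2,\qquad s_I=\sum_{j\in I}|f_j|^2,\qquad h_I=|F_I|^2-s_I.$$

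**A fourth-moment bound.** We first show that
$$\|h_I\|_2^2\lesssim A_IE_I, \tag{14}$$
using the type IV superorthogonality of Gressman, Pierce, Roos and Yung [GPRY].

Take points $\zeta_1,\dots,\zeta_4$ from four distinct sets $K_j$, in increasing order. Comparing first coordinates excludes $\zeta_1+\zeta_2=\zeta_3+\zeta_4$ and $\zeta_1+\zeta_3=\zeta_2+\zeta_4$. By (★), the vectors $\zeta_2-\zeta_1$ and $\zeta_4-\zeta_3$ have different slopes, which excludes $\zeta_1+\zeta_4=\zeta_2+\zeta_3$. Hence $\int f_jf_k\overline{f_lf_m}=0$ whenever the four indices are distinct.

Expanding, with all indices in $I$, we get
$$\Big\|F_I^2-\sum_jf_j^2\Big\|_2^2=4\sum_j\int|f_j|^2|F_I-f_j|^2-2\sum_{j\ne k}\int|f_jf_k|^2\le8\int\big(s_I|F_I|^2+s_I^2\big).$$
Thus $\|F_I\|_4^4\lesssim\|s_I\|_2\|F_I\|_4^2+\|s_I\|_2^2$. It follows that $\|F_I\|_4^4\lesssim\|s_I\|_2^2\le A_IE_I$, which gives (14).

**Separated pairs.** Let $(J_1,J_2)$ be separated, and put $A=A_{J_1}+A_{J_2}$ and $E=E_{J_1}+E_{J_2}$. We claim that
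$$\lambda^6|U_\lambda(J_1,J_2)|\lesssim A^2E. \tag{15}$$
Normalize $A=1$. For $\lambda<\lambda_0$, use Chebyshev's inequality and $\|F_{J_1}\|_2^2=E_{J_1}$.

For $\lambda\ge\lambda_0$, take $\kappa$ and $g$ as in Lemma 7. The lemma applies with some $r_0$, because $g$ is integrable. Since $\sum_Is_I\le1$, we have $(g-1)_+\le|\sum_Ih_I|$. By (★), the $h_I$ have disjoint spectra, and $h_I=0$ for singletons. So (9) and (14) give
$$|U_\lambda(J_1,J_2)|\lesssim\lambda^{-4}\sum_I\|h_I\|_2^2\lesssim\lambda^{-4}\kappa E\lesssim\lambda^{-6}E.$$

**Proof of (4).** We prove $\lambda^6|\{|F_J|>\lambda\}|\le MA_J^2E_J$ by induction on $\#J$. For singletons it holds with constant 1. Otherwise apply Lemma 5. The blocks that are not singletons contribute at most
$$6^6M\sum_IA_I^2E_I\le6^6L^{-2}MA_J^2E_J\le\tfrac M2A_J^2E_J.$$
By (15), the singletons and separated pairs together contribute at most $C'A_J^2E_J$, with $C'\ge1$ absolute. Take $M=2C'$.

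**Proof of (5).** Put $w_j=\|f_j\|_p^2$, and normalize so that $\sum_jw_j=1$. Choose $\varphi_j$ with $\|\varphi_j\|_1\lesssim1$ such that $\widehat{\varphi_j}$ equals 1 on the $j$-th parallelogram and is supported in its double. Give $\{1,\dots,N\}\times\mathbb R^2$ the measure $\nu=w\otimes dz$, and define
$$\mathcal Th=\sum_j\sqrt{w_j}\,\varphi_j*h(j,\cdot).$$
By orthogonality, $\mathcal T:L^2(\nu)\to L^2$ has norm $O(1)$. If $|h|\le\mathbf 1_Y$ with $\nu(Y)<\infty$, then (4) gives $\lambda^6|\{|\mathcal Th|>\lambda\}|\lesssim\nu(Y)$. So $\mathcal T$ is of restricted weak type $(6,6)$.

By Marcinkiewicz interpolation, $\mathcal T:L^p(\nu)\to L^p$ has norm $O_p(1)$ for $2\le p<6$. Apply this to $h(j,\cdot)=f_j/\sqrt{w_j}$, which has norm 1 and satisfies $\mathcal Th=\sum_jf_j$. ∎
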